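\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bff{{\mathbf f}}
\def\bfn{{\mathbf n}}
\def\bfx{{\mathbf x}}
\def\bfy{{\mathbf y}}
\def\bfbet{{\boldsymbol\beta}}
\def\bfgam{{\boldsymbol\gamma}}
\def\calA{{\mathcal A}}
\def\calB{{\mathcal B}}
\def\calS{{\mathcal S}}
\def\calT{{\mathcal T}}
\def\calU{{\mathcal U}}
\def\calV{{\mathcal V}}
\def\dbN{{\mathbb N}}
\def\dbR{{\mathbb R}}
\def\dbT{{\mathbb T}}
\def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Small fractional parts]{Decoupling and small fractional parts\\ of sums of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_s$ be real polynomials of degree at most $k$ that vanish at the origin, and consider the least distance from
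\[
f_1(x_1)+\ldots+f_s(x_s)
\]
to an integer, as $\bfx$ runs over the non-zero integer points of $[0,X]^s$. We show that this distance is $O(X^{-1/k+\eps})$ as soon as $s\ge 2$, and that it is $O(X^{-cs/k})$ for $2\le s\le k/\log k$, where $c>0$ is absolute. The exponents previously available have order $s/k^2$. In the proofs, decoupling for the cone over the moment curve takes the place of pointwise bounds for Weyl sums.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the fractional parts of sums of polynomials in separate variables, and the way in which the bounds for them depend on the degree. Let $k\ge 2$, and let $f_1,\ldots,f_s$ be real polynomials of degree at most $k$ with $f_i(0)=0$. With $\|\theta\|$ denoting the distance from $\theta$ to the nearest integer, put
\begin{equation}\label{1.1}
\mu(\bff;X)=\min_{\substack{0\le x_1,\ldots,x_s\le X\\ \bfx\ne{\mathbf 0}}}
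\|f_1(x_1)+\ldots+f_s(x_s)\|,
\end{equation}
the variables being integers. The problem, which goes back to Hardy and Littlewood, is to find exponents $\sigma$ for which $\mu(\bff;X)\ll X^{-\sigma+\eps}$ uniformly in the coefficients. We call such exponents \emph{admissible}.

We begin with the history of the case $s=1$. Weyl differencing leads to the exponent $2^{1-k}$, through work of Heilbronn \cite{Hei1948}, Danicic, Schmidt and Baker, while Vinogradov's method gives an exponent of order $1/(k^2\log k)$. An account of both may be found in \cite{Bak1986}. Wooley \cite{Woo2012a} removed the logarithm. After the proof of the main conjecture in Vinogradov's mean value theorem \cite{BDG2016,Woo2019}, Baker \cite{Bak2016} obtained the exponent $1/(2k(k-1))$, and Hu \cite{Hu2026} has recently improved this to $1/(k(k-1))$. For the monomial $\alpha x^k$, smooth Weyl sums yield an exponent of order $1/(k\log k)$ (see \cite{Woo1995}). That argument uses a multiplicative structure which a general polynomial lacks.

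For $s\ge 2$, most attention has gone to the additive forms $\alpha_1x_1^k+\ldots+\alpha_sx_s^k$. Here Cook \cite{Coo1972} obtained the exponent $s2^{1-k}$ for $s\le 2^{k-1}$. When $k\ge 6$, Baker \cite[Theorem 3]{Bak2016} obtained $s/(k(k-1))$ for $s\le k(k-1)$, and Yeon \cite{Yeo2022} sharpened this for $2k<s<k(k-1)$, reaching the exponent $1$ at $s=k(k+1)/2$. Yeon also obtained the exponent $1$ for a wide class of inhomogeneous polynomials, using about $k^2$ variables. In all of these results a single variable contributes $O(k^{-2})$ to the exponent. This is the size of the saving in the estimate
\begin{equation}\label{1.2}
\sum_{1\le x\le X}e(f(x))\ll X^{1+\eps}\Theta^{1/(k(k-1))},\qquad
\Theta=q^{-1}+X^{-1}+qX^{-k},
\end{equation}
valid when $f$ has degree $k$ and its leading coefficient $\alpha$ satisfies
\begin{equation}\label{1.3}
|\alpha-a/q|\le q^{-2},\qquad a\in\dbZ,\quad q\in\dbN,\quad (a,q)=1.
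\end{equation}
Here $e(z)=e^{2\pi iz}$. It is conjectured that (\ref{1.2}) holds with $1/k$ in place of $1/(k(k-1))$ (see \cite[Chapter 3]{Mon1994}), and this points to admissible exponents of order $s/k$. As far as we know, however, no exponent of larger order than $k^{-2}$ has been established for general polynomials with any fixed $s$.

We obtain exponents of the order $s/k$ unconditionally, provided that at least two variables are present. The first of our theorems treats exactly two.

\begin{theorem}\label{theorem1.1}
Let $k\ge 2$, and let $f_1$ and $f_2$ be real polynomials of degree at most $k$ with $f_1(0)=f_2(0)=0$. Then for each $\eps>0$ one has
\[
\mu(f_1,f_2;X)\ll X^{-1/k+\eps},
\]
where the implicit constant depends only on $k$ and $\eps$.
\end{theorem}

This exponent exceeds those quoted above for every $k\ge 5$, even in the case of additive forms. For example, it replaces $1/8$ by $1/5$ when $k=5$, and $1/15$ by $1/6$ when $k=6$. Our second theorem shows that further variables continue to contribute at the same rate, apart from a constant factor.

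\begin{theorem}\label{theorem1.2}
Let $2\le s\le k$, and let $f_1,\ldots,f_s$ be real polynomials of degree at most $k$ with $f_i(0)=0$. Then
\[
\mu(\bff;X)\ll X^{-\sigma},\qquad\text{where}\qquad
\sigma^{-1}=6000\Bigl(\frac{k}{s}+\log s\Bigr),
\]
and the implicit constant depends only on $k$.
\end{theorem}

No attempt has been made to optimise the constant $6000$. Surplus variables may be set equal to zero, so for every $s\ge 2$ there is an admissible exponent of order $\min\{s/k,1/\log k\}$. This is of larger order than $s/k^2$ whenever $s=o(k^2/\log k)$.

Behind these theorems lies the fact that the values of a single polynomial are evenly spread at the scale $X^{-1/k+\eps}$, if one tolerates a small proportion of exceptional intervals. By comparison, the estimate (\ref{1.2}) controls only intervals of length $X^{-O(1/k^2)}$.

\begin{theorem}\label{theorem1.3}
Let $f$ be a real polynomial of degree $k\ge 2$ whose leading coefficient satisfies (\ref{1.3}), and define $\Theta$ by (\ref{1.2}). For $X\in\dbN$ and $0<\delta\le 1/2$, let $\rho(\theta)$ be the number of integers $x$ with $1\le x\le X$ and $\|f(x)-\theta\|\le\delta$. Then
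\[
\int_0^1|\rho(\theta)-2\delta X|\d\theta\ll \delta X^{1+\eps}(\delta^{-k}\Theta)^{1/k^2}.
\]
\end{theorem}

We cannot rule out that $\theta=0$ is one of the exceptional points, and so we obtain no improvement in the case $s=1$ of (\ref{1.1}). With two variables the difficulty disappears, because two subsets of the circle must meet if each has measure exceeding $1/2$.

Our argument follows Vinogradov in replacing $f(x)$ by its translates $f(y+z)$, regarded as polynomials in a new variable $z$. We apply this procedure to the indicator function of a neighbourhood of the set of values, keeping all of its Fourier modes together. The mean value estimate that this requires is proved in \S2 by means of decoupling. In \S3 we deduce that a set which misses half of the circle, at the scale $1/M$, can contain little more than $M^{d+1}$ essentially distinct polynomial sequences of degree $d$. Theorem \ref{theorem1.1} follows in \S4 from the box principle. To handle more variables we need a large supply of such sequences, and in \S5 we show that sumsets provide one unless the degree can be halved on a progression. We combine this dichotomy with Pl\"unnecke's inequality in \S6 to prove Theorem \ref{theorem1.2}. The proof of Theorem \ref{theorem1.3} and some comments on the limits of the method occupy \S7.

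Throughout, $X$ may be assumed large, and an estimate containing $\eps$ is claimed for every $\eps>0$. Constants implicit in the symbols $\ll$, $\gg$ and $O$ may depend on $\eps$, on degrees and numbers of summands, and on the parameters named $A$ and $\eta$. They never depend on the coefficients of a polynomial. We write $\dbT=\dbR/\dbZ$, and $\|G\|_w$ for the $L^w$-norm of a function on a torus with respect to Haar probability measure. The greatest common divisor of $a$ and $b$ is $(a,b)$. When $\calS$ is a subset of an abelian group, $n\calS$ denotes the set of sums of $n$ elements of $\calS$.

\section{A mean value estimate via decoupling}
In this section and the next, $d$ is a natural number and $w=d(d+1)$. For $\bfbet=(\beta_0,\ldots,\beta_d)\in\dbT^{d+1}$ and $z\in\dbZ$, we put
\[
\psi(z;\bfbet)=\beta_0+\beta_1z+\ldots+\beta_dz^d.
\]
The one deep result that we use is the decoupling theorem of Bourgain, Demeter and Guth, which we record in a periodic form.

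\begin{lemma}\label{lemma2.1}
Let $H\in\dbN$, let $L_1,\ldots,L_d$ be positive numbers, and let $g_0,\ldots,g_{H-1}$ be trigonometric polynomials on $\dbT^d$. Suppose that for each frequency $\bfn$ of $g_h$ there is a number $u\in[h/H,(h+1)/H]$ with
\[
|n_j/L_j-u^j|\le H^{-d}\quad(1\le j\le d).
\]
Then there is a constant $C=C(d,\eps)\ge 1$ for which
\[
\Bigl\|\sum_h g_h\Bigr\|_w\le CH^\eps\Bigl(\sum_h\|g_h\|_w^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
When $d=1$ this follows from Parseval's identity. When $d\ge 2$, the decoupling theorem for the moment curve (see \cite[Theorem 1.2]{BDG2016} or \cite[Theorem 1.2]{GLYZ2021}) gives the same inequality in $L^w(\dbR^d)$, for any functions of which the $h$-th has Fourier support within $O(H^{-d})$ of the arc
\[
\{(u,u^2,\ldots,u^d):h/H\le u\le(h+1)/H\}.
\]
Apply it to the functions $g_h(x_1/L_1,\ldots,x_d/L_d)\phi(\bfx/T)$, where $\phi$ is a non-zero Schwartz function with compact Fourier support. The lemma follows on dividing by $T^{d/w}$ and letting $T\to\infty$.
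\end{proof}

Given $M,Z\in\dbN$, we consider functions of the shape
\begin{equation}\label{2.1}
G(\bfbet)=\sum_{1\le z\le Z}\Psi_z(\psi(z;\bfbet)),
\end{equation}
in which each $\Psi_z$ is a trigonometric polynomial on $\dbT$ satisfying
\begin{equation}\label{2.2}
\deg\Psi_z\le M,\qquad \int_{\dbT}\Psi_z(\theta)\d\theta=0,\qquad
\sup_\theta|\Psi_z(\theta)|\le 1.
\end{equation}
The frequencies of $G$ are the points $\nu(1,z,\ldots,z^d)$ with $1\le|\nu|\le M$, and these lie on a cone. The next theorem is an instance of decoupling for such cones (compare \cite{BD2015,BGHS2021}). We include a proof, which uses the iteration of Pramanik and Seeger \cite{PS2007}.

\begin{theorem}\label{theorem2.2}
When $G$ is given by (\ref{2.1}) and (\ref{2.2}), one has
\[
\int_{\dbT^{d+1}}|G(\bfbet)|^w\d\bfbet\ll(MZ)^\eps Z^{w/2}.
\]
\end{theorem}

\begin{proof}
Let $H\in\dbN$ and $U\ge 1$. We first show that whenever $m\ge 0$, and $\Phi_z$ $(0\le z<H^m)$ are trigonometric polynomials with all frequencies in $[U,U(1+H^{-d})]$, then
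\begin{equation}\label{2.3}
\Bigl\|\sum_{0\le z<H^m}\Phi_z(\psi(z;\cdot))\Bigr\|_w
\le(CH^\eps)^m\Bigl(\sum_{0\le z<H^m}\|\Phi_z\|_w^2\Bigr)^{1/2}.
\end{equation}
For $m=0$ this is an identity, since $\psi(0;\bfbet)=\beta_0$. Suppose that $m\ge 1$, and that (\ref{2.3}) is known with $m-1$ in place of $m$. For $0\le h<H$, let $J_h$ be the set of integers $z$ with $hH^{m-1}\le z<(h+1)H^{m-1}$, and put
\[
G_h(\bfbet)=\sum_{z\in J_h}\Phi_z(\psi(z;\bfbet)).
\]

Fix $\beta_0$. As a function of $\beta_1,\ldots,\beta_d$, the sum $G_h$ has frequencies $(\nu z,\ldots,\nu z^d)$, with $z\in J_h$ and $1\le\nu/U\le 1+H^{-d}$. The hypothesis of Lemma \ref{lemma2.1} is therefore satisfied with $L_j=UH^{mj}$ and $u=zH^{-m}$. We apply that lemma, and then integrate over $\beta_0$ using the triangle inequality in $L^{w/2}$. This gives
\begin{equation}\label{2.4}
\Bigl\|\sum_hG_h\Bigr\|_w\le CH^\eps\Bigl(\sum_h\|G_h\|_w^2\Bigr)^{1/2}.
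\end{equation}
Next define $\bfbet'$ by the polynomial identity $\psi(z+hH^{m-1};\bfbet)=\psi(z;\bfbet')$. The map $\bfbet\mapsto\bfbet'$ is given by a unipotent integer matrix, and so preserves the measure on $\dbT^{d+1}$. Hence the inductive hypothesis yields
\[
\|G_h\|_w\le(CH^\eps)^{m-1}\Bigl(\sum_{z\in J_h}\|\Phi_z\|_w^2\Bigr)^{1/2}.
\]
Together with (\ref{2.4}), this proves (\ref{2.3}).

Now fix an integer $m\ge d/\eps$ and take $H=\lfloor Z^{1/m}\rfloor+1$, so that $Z<H^m\ll Z$ and $H^d\ll Z^\eps$. Partition $[1,M]$ into $O(H^d\log(2M))$ intervals, each contained in one of the shape $[U,U(1+H^{-d})]$. The part of $\Psi_z$ with frequencies in one of these intervals is the convolution of $\Psi_z$ with a modulated Dirichlet kernel, and so is $O(\log(2M))$ pointwise. We apply (\ref{2.3}) to these parts, taking $\Phi_z=0$ when $z=0$ or $z>Z$. Negative frequencies are treated in the same way after conjugation, and the frequency $0$ is absent by (\ref{2.2}). The triangle inequality then gives
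\[
\|G\|_w\ll H^d(\log(2M))^2(CH^\eps)^mZ^{1/2}\ll(\log(2M))^2Z^{1/2+2\eps},
\]
and the theorem follows.
\end{proof}

\section{Polynomial sequences confined to thin sets}
Given $d$, $M$ and $Z$, we put $L_j=MZ^j$ $(0\le j\le d)$ and partition $\dbT^{d+1}$ into the boxes
\[
\prod_{j=0}^d\bigl[c_j/L_j,(c_j+1)/L_j\bigr)\qquad(c_j\in\dbZ,\ 0\le c_j<L_j).
\]
We call these boxes \emph{cells}, and we write $N(\calU)$ for the number of cells that meet a set $\calU\subseteq\dbT^{d+1}$. A standard large sieve argument converts Theorem \ref{theorem2.2} into a discrete estimate.

\begin{lemma}\label{lemma3.1}
Let $G$ be given by (\ref{2.1}) and (\ref{2.2}). Suppose that no cell contains more than $\kappa$ terms of the sequence $\bfbet_1,\ldots,\bfbet_T$. Then
\[
\sum_{i=1}^T|G(\bfbet_i)|^w\ll\kappa M^{d+1}Z^w(MZ)^\eps.
\]
\end{lemma}

\begin{proof}
Let $V_j$ be the de la Vall\'ee Poussin kernel whose Fourier coefficients are equal to $1$ on $[-L_j,L_j]$, so that
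\begin{equation}\label{3.1}
V_j(\theta)\ll L_j(1+L_j\|\theta\|)^{-2}.
\end{equation}
Put $V(\bfbet)=V_0(\beta_0)\cdots V_d(\beta_d)$. Since $G$ has degree at most $L_j$ in $\beta_j$, we have $G=G*V$. Also $\|V\|_1\ll 1$, and so H\"older's inequality gives
\[
|G(\bfbet_i)|^w\ll\int_{\dbT^{d+1}}|G(\bfgam)|^w|V(\bfbet_i-\bfgam)|\d\bfgam .
\]
By summing (\ref{3.1}) over the cells, we find that uniformly in $\bfgam$ one has
\[
\sum_{i=1}^T|V(\bfbet_i-\bfgam)|\ll\kappa L_0\cdots L_d=\kappa M^{d+1}Z^{w/2}.
\]
An application of Theorem \ref{theorem2.2} completes the proof.
\end{proof}

We say that a finite set $\calV\subset\dbT$ is \emph{$M$-thin} when the set of points lying within a distance $2/M$ of $\calV$ has measure at most $1/2$. If neither $\calV_1$ nor $\calV_2$ is $M$-thin, then the corresponding neighbourhoods of $\calV_1$ and $-\calV_2$ intersect. In that case
\begin{equation}\label{3.2}
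\|\theta_1+\theta_2\|\le 4/M\quad\text{for some $\theta_1\in\calV_1$ and $\theta_2\in\calV_2$.}
\end{equation}
The following lemma is our means of showing that a set is not thin. It is a periodic relative of the restricted projection theorems of Gan, Guo and Wang \cite{GGW2022} and of Jeon and Oh \cite{JO2026}, which also rest on decoupling.

\begin{lemma}\label{lemma3.2}
Let $\calV$ be $M$-thin, let $\tau_1,\ldots,\tau_Z\in\dbT$, and let $\calU\subseteq\dbT^{d+1}$. Suppose that
\[
\psi(z;\bfbet)+\tau_z\in\calV\quad(\bfbet\in\calU,\ 1\le z\le Z).
\]
Then $N(\calU)\ll M^{d+1}(MZ)^\eps$.
\end{lemma}

\begin{proof}
Let $\calA$ be the set of points within $2/M$ of $\calV$, and let $\Phi$ be the convolution of the indicator function of $\calA$ with the Fej\'er kernel
\[
M^{-1}\bigl(\sin(\pi M\theta)/\sin(\pi\theta)\bigr)^2.
\]
Then $\Phi$ has degree less than $M$, and $0\le\Phi\le 1$. The kernel has integral $1$ and is at most $(4M\|\theta\|^2)^{-1}$, so its integral over $\|\theta\|>2/M$ is at most $1/4$. Thus $\Phi\ge 3/4$ on $\calV$. It follows that $\Psi=\Phi-\operatorname{mes}(\calA)$ satisfies $\Psi\ge 1/4$ on $\calV$.

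The functions $\Psi_z(\theta)=\Psi(\theta+\tau_z)$ satisfy (\ref{2.2}), and for the associated sum (\ref{2.1}) we have $G(\bfbet)\ge Z/4$ throughout $\calU$. Select one point of $\calU$ from each cell that meets $\calU$. Then Lemma \ref{lemma3.1}, with $\kappa=1$, shows that
\[
N(\calU)(Z/4)^w\ll M^{d+1}Z^w(MZ)^\eps ,
\]
as required.
\end{proof}

\section{Two polynomials}
We can now prove Theorem \ref{theorem1.1}. The idea of forcing two translates of a polynomial into the same cell belongs to Vinogradov's method, and it appears in a form close to ours in \cite{Hu2026}. Our cells also record the constant coefficient, and for this reason a coincidence produces a small fractional part at once.

Fix $\eta$ with $0<\eta<1/k$, and put
\[
d=k-1,\qquad M=\lfloor X^{1/k-\eta}\rfloor,\qquad Z=\lfloor X/2\rfloor .
\]
For $i=1,2$, let $\calV_i$ be the set of values of $f_i(x)$ modulo $1$ with $1\le x\le X$. If neither set is $M$-thin, then (\ref{3.2}) shows that $\mu(f_1,f_2;X)\le 4/M$. By symmetry, we may therefore suppose that $\calV_1$ is $M$-thin.

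Let $\alpha$ be the coefficient of $x^k$ in $f_1$, which may be zero. For $1\le y\le Z$, define $\bfbet(y)$ by the polynomial identity
\begin{equation}\label{4.1}
f_1(y+z)=\alpha z^k+\psi(z;\bfbet(y)).
\end{equation}
When $1\le z\le Z$, the left hand side lies in $\calV_1$ modulo $1$. So Lemma \ref{lemma3.2} applies with $\tau_z=\alpha z^k$, and it shows that the points $\bfbet(y)$ occupy
\[
O(M^kX^\eps)=O(X^{1-k\eta+\eps})
\]
cells. For small $\eps$ and large $X$ this number is less than $Z$. Hence there are integers $y$ and $y'$, with $1\le y<y'\le Z$, for which
\[
\|\beta_j(y')-\beta_j(y)\|\le M^{-1}Z^{-j}\quad(0\le j\le k-1).
\]
We subtract the identity (\ref{4.1}) for $y$ from that for $y'$, and substitute $z=-y$. Since $f_1(0)=0$, we obtain
\[
\|f_1(y'-y)\|=\|\psi(-y;\bfbet(y')-\bfbet(y))\|\le\sum_{j=0}^{k-1}y^jM^{-1}Z^{-j}\le k/M.
\]
The choice $\bfx=(y'-y,0)$ now shows that $\mu(f_1,f_2;X)\le k/M$. In both cases we have $\mu(f_1,f_2;X)\ll X^{-1/k+\eta}$, and Theorem \ref{theorem1.1} is proved.

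\section{The growth of sumsets}
Let $R$ be a large integer, and let $f$ be a real polynomial of degree at most $d$. Writing $f^{[j]}=f^{(j)}/j!$, we have
\[
f(r+yz)=\sum_{j=0}^dy^jf^{[j]}(r)z^j.
\]
We denote by $\calS(f)$ the subset of $\dbT^{d+1}$ consisting of the coefficient vectors
\begin{equation}\label{5.1}
\bigl(y^jf^{[j]}(r)\bigr)_{0\le j\le d}\qquad(r,y\in\dbZ,\ 0\le r\le R,\ 1\le y\le R).
\end{equation}
We shall show that the iterated sumsets of $\calS(f)$ are large, unless the upper half of the coefficients of $f$ lie close to rationals with a small common denominator. Two elementary lemmas are needed. The first concerns power sums to a modulus that may be barely larger than the variables, and uses the elimination familiar from Prony's method.

\begin{lemma}\label{lemma5.1}
Let $n,l,A\in\dbN$, and let $q$ be an integer with $R<q\le R^A$. Then, as $\bfy$ runs over the integer points of $[1,R]^n$, the vector
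\[
(y_1^j+\ldots+y_n^j)_{l\le j<l+2n}
\]
takes $\gg R^{n-\eps}$ distinct values modulo $q$.
\end{lemma}

\begin{proof}
Let $0<\eta<1$. Call $\bfy$ \emph{good} when $(y_a,q)\le R^\eta$ and $(y_a-y_b,q)\le R^\eta$ for all $a\ne b$. The number of integers $h$ with $|h|\le R$ and $(h,q)>R^\eta$ is at most
\[
\sum_{\substack{e\mid q\\ e>R^\eta}}(2R/e+1)\ll R^{1-\eta+\eps}.
\]
So there are $\gg R^n$ good tuples when $R$ is large.

Fix a good tuple $\bfy'$, and let $\bfy$ be a good tuple giving the same vector modulo $q$. For $1\le i\le n$, the polynomial
\[
\Upsilon(x)=x^l\prod_{a\ne i}(x-y_a)\prod_{a=1}^n(x-y_a')
\]
is an integral combination of the monomials $x^j$ with $l\le j<l+2n$. Consequently
\[
\Upsilon(y_i)=\sum_{a=1}^n\Upsilon(y_a)\equiv\sum_{a=1}^n\Upsilon(y_a')=0\pmod q.
\]
There is therefore a factorisation $q=e_0e_1\cdots e_n$ in which
\[
e_0\mid y_i^l\prod_{a\ne i}(y_i-y_a)\qquad\text{and}\qquad e_a\mid y_i-y_a'\quad(1\le a\le n).
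\]
Since $\bfy$ is good, we have $e_0\le R^{(l+n)\eta}$. When $1\le a<b\le n$, the integer $(e_a,e_b)$ divides both $q$ and $y_a'-y_b'$, and so is at most $R^\eta$. Writing $B=l+n+n^2$, we deduce that
\[
\operatorname{lcm}(e_1,\ldots,e_n)\ge e_1\cdots e_n\prod_{1\le a<b\le n}(e_a,e_b)^{-1}\ge R^{1-B\eta}.
\]
The factorisation and $\bfy'$ determine $y_i$ modulo this least common multiple, and there are $O(R^\eps)$ factorisations. Thus there are $O(R^{B\eta+\eps})$ possibilities for each $y_i$. The number of distinct vectors is therefore $\gg R^{n-nB\eta-\eps}$, and the lemma follows on taking $\eta$ small.
\end{proof}

The second lemma provides a translation after which little cancellation occurs in certain rational coefficients.

\begin{lemma}\label{lemma5.2}
Let $A\in\dbN$ and $1\le l\le d$. For $l\le j\le d$, let $Q_j\le R^A$ be a natural number, and let $g_j\in\dbZ[x]$ have degree at most $d$. Suppose that the greatest common divisor of $Q_j$ and the coefficients of $g_j$ divides $d!$. Then, when $R$ is large in terms of $d$ and $A$, there is an integer $r$ with $1\le r\le R$ and
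\[
\prod_{j=l}^d(g_j(r),Q_j)\le R.
\]
\end{lemma}

\begin{proof}
Put $L=2Ad^2$ and $W=d!\prod_{1\le a<b\le L}(b-a)$. Suppose that a prime power divides $(g_j(r),Q_j)$ for $d+1$ values of $r$ in $[1,L]$. By Cramer's rule, it divides the product of their Vandermonde determinant with each coefficient of $g_j$. Since it also divides $Q_j$, it divides $W$. Hence, for each prime $p$, there are at most $d$ values of $r\in[1,L]$ for which $p$ divides $(g_j(r),Q_j)$ to a higher power than it divides $W$. It follows that
\[
\prod_{r=1}^L(g_j(r),Q_j)\le W^LQ_j^d.
\]
On multiplying over $j$ and taking $L$-th roots, we find that for some $r\in[1,L]$ the product in the lemma is at most $W^dR^{Ad^2/L}=W^dR^{1/2}$. This suffices when $R$ is large.
\end{proof}

We are now able to prove the dichotomy. Cells are defined as in \S3, by means of $d$, $M$ and $Z$.

\begin{lemma}\label{lemma5.3}
Let $d\ge 8$ and $n=\lfloor d/8\rfloor$. Suppose that $R$ is large in terms of $d$, and that $Z\ge R^{20}$. Then for each real polynomial $f(x)=\alpha_1x+\ldots+\alpha_dx^d$, at least one of the following holds:
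\begin{enumerate}
\item[(i)] one has $N(n\calS(f))\ge R^{n/3}$;
\item[(ii)] there is a natural number $v\le R^2$ with $\|v\alpha_j\|\le vZ^{-j}$ for $d/2<j\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
m=\lfloor d/2\rfloor+1,\qquad l=m-2n+1,\qquad H=R^{d+1},
\]
and note that $l>d/4\ge 2n$. For $0\le r\le R$ and $\bfy\in[1,R]^n$, the set $n\calS(f)$ contains the point $\bfbet(r,\bfy)$ whose $j$-th coordinate is $f^{[j]}(r)(y_1^j+\ldots+y_n^j)$. If $\bfbet(r,\bfy)$ and $\bfbet(r,\bfy')$ lie in the same cell, then the integers $h_j=\sum_i\bigl(y_i^j-(y_i')^j\bigr)$ satisfy
\begin{equation}\label{5.2}
|h_j|\le H\qquad\text{and}\qquad\|h_jf^{[j]}(r)\|\le Z^{-j}\qquad(l\le j\le d).
\end{equation}

Suppose first that there exist $r$ and $j$, with $0\le r\le R$ and $l\le j\le d$, such that $\|hf^{[j]}(r)\|>Z^{-j}$ for all integers $h$ with $1\le h\le H$. Then (\ref{5.2}) forces $h_j=0$, and so $N(n\calS(f))$ is at least the number of distinct sums $y_1^j+\ldots+y_n^j$. We bound this number by the method of diminishing ranges (see \cite[\S5.4]{Vau1997}). Put $R_1=R/2$ and $R_{i+1}=\frac12R_i^{1-1/j}$, and restrict $y_i$ to $(R_i,2R_i]$. If two such tuples differ first at the index $i$, then their $i$-th terms differ by more than $jR_i^{j-1}$. The later terms differ in total by at most
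\[
\sum_{i<a\le n}(2R_a)^j=\sum_{i\le a<n}R_a^{j-1}\le 2R_i^{j-1}.
\]
The sums are therefore distinct. Since $(1-1/j)^n\ge 1-n/j\ge 1/2$, we have $R_i\gg R^{1/2}$ for each $i$. Thus $N(n\calS(f))\gg R^{n/2}$, and (i) holds.

From now on we may suppose that
\begin{equation}\label{5.3}
\min_{1\le h\le H}\|hf^{[j]}(r)\|\le Z^{-j}\qquad(0\le r\le R,\ l\le j\le d).
\end{equation}
The case $r=0$ supplies coprime integers $a_j$ and $q_j$ with
\begin{equation}\label{5.4}
1\le q_j\le H\qquad\text{and}\qquad|\alpha_j-a_j/q_j|\le Z^{-j}\qquad(l\le j\le d).
\end{equation}
Let $Q_j$ be the least common multiple of $q_j,\ldots,q_d$, put $Q_{d+1}=1$, and write
\[
g_j(x)=\sum_{i=j}^d\binom{i}{j}\frac{Q_ja_i}{q_i}x^{i-j}.
\]
No prime divides $Q_j$ and all of the integers $Q_ja_i/q_i$ $(j\le i\le d)$, and each binomial coefficient here divides $d!$. Also $Q_j\le H^d$. Hence Lemma \ref{lemma5.2} provides an integer $r\in[1,R]$, which we now fix, for which the product $E=\prod_{j=l}^d(g_j(r),Q_j)$ satisfies $E\le R$. Since $r\le Z$, it follows from (\ref{5.4}) that
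\begin{equation}\label{5.5}
f^{[j]}(r)-g_j(r)/Q_j\ll Z^{-j}.
\end{equation}

We claim that for $l\le j\le d$ one has $Q_j\le HR$, and moreover that
\begin{equation}\label{5.6}
Q_j\mid hE\quad\text{whenever}\quad|h|\le H\quad\text{and}\quad\|hf^{[j]}(r)\|\le Z^{-j}.
\end{equation}
We argue by downward induction on $j$. Given that $Q_{j+1}\le HR$, we have $Q_j\le q_jQ_{j+1}\le H^2R$. When $h$ is as in (\ref{5.6}), it follows from (\ref{5.5}) and the bound $Z^j\ge R^{5d}$ that
\[
Q_j\|hg_j(r)/Q_j\|\ll H^3RZ^{-j}\le R^{4-2d}.
\]
The left hand side is an integer, and so vanishes when $R$ is large. Thus $Q_j$ divides $hg_j(r)$, and hence also $hE$. This proves (\ref{5.6}). On taking $h$ to be the integer furnished by (\ref{5.3}), we obtain $Q_j\le HR$, and the claim follows.

If $Q_m\le R^2$, then (\ref{5.4}) shows that (ii) holds with $v=Q_m$. Otherwise the integer $q=Q_m/(Q_m,E)$ satisfies $R<q\le HR$. For $l\le j\le m$ we have $Q_m\mid Q_j$, so (\ref{5.2}) and (\ref{5.6}) imply that $q\mid h_j$. The cell containing $\bfbet(r,\bfy)$ therefore determines the sums $y_1^j+\ldots+y_n^j$ modulo $q$ for $l\le j<l+2n$. By Lemma \ref{lemma5.1} we have $N(n\calS(f))\gg R^{n-\eps}$, and (i) holds once more.
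\end{proof}

\section{Descent: the proof of Theorem \ref{theorem1.2}}
Alternative (i) of Lemma \ref{lemma5.3} concerns repeated use of one polynomial, whereas in (\ref{1.1}) each polynomial may be used only once. We pass from one situation to the other by means of Pl\"unnecke's inequality (see \cite{Pet2012}). This states that when $\calA$ and $\calB$ are finite non-empty subsets of an abelian group with $|\calA+\calB|\le K|\calA|$, then
\begin{equation}\label{6.1}
|n\calB|\le K^n|\calA|\quad(n\in\dbN).
\end{equation}

\begin{lemma}\label{lemma6.1}
Let $d,t,b,A\in\dbN$ satisfy $d\ge 8$ and $b\ge 100+6d/t$. Suppose that $M$ is large in terms of $d$, $t$ and $A$, that $R=M^b$, and that $R^{20}\le Z\le M^A$. Let $F_1,\ldots,F_t$ be polynomials satisfying alternative {\rm (i)} of Lemma \ref{lemma5.3}. Then the set of values modulo $1$ of
\[
F_1(x_1)+\ldots+F_t(x_t)\qquad(1\le x_1,\ldots,x_t\le 2RZ)
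\]
is not $M$-thin.
\end{lemma}

\begin{proof}
Suppose that this set is $M$-thin, and put $\calU=\calS(F_1)+\ldots+\calS(F_t)$. When $\bfbet\in\calU$ and $1\le z\le Z$, it follows from (\ref{5.1}) that $\psi(z;\bfbet)$ has the shape $\sum_iF_i(r_i+y_iz)$, with $1\le r_i+y_iz\le 2RZ$. Lemma \ref{lemma3.2} therefore gives
\[
N(\calU)\ll M^{d+1}(MZ)^\eps\ll M^{2d}.
\]

The corners $(c_j/L_j)_{0\le j\le d}$ of the cells form a finite subgroup of $\dbT^{d+1}$. Let $\calS_i^*$ be the set obtained from $\calS(F_i)$ by moving each point to this corner of its cell. Put $\calT_0=\{{\mathbf 0}\}$ and $\calT_i=\calT_{i-1}+\calS_i^*$, and write $n=\lfloor d/8\rfloor$. The rounding displaces a sum of boundedly many points by boundedly many cells in each coordinate. Hence
\[
|\calT_t|\ll N(\calU)\ll M^{2d}\qquad\text{and}\qquad|n\calS_i^*|\gg N(n\calS(F_i))\ge M^{bn/3}.
\]
The ratios $|\calT_i|/|\calT_{i-1}|$ have product $|\calT_t|$, so one of them is at most $|\calT_t|^{1/t}$. For the corresponding index $i$, the inequality (\ref{6.1}) yields
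\[
M^{bn/3}\ll|n\calS_i^*|\le|\calT_t|^{n/t}|\calT_{i-1}|\le|\calT_t|^{1+n/t}\ll M^{2d(1+n/t)}.
\]
But $d\le 15n$, and so
\[
2d(1+n/t)\le(90+6d/t)n/3\le(b-10)n/3.
\]
For large $M$ this is a contradiction.
\end{proof}

We turn to the proof of Theorem \ref{theorem1.2}, and begin by choosing the parameters. Put
\[
\Lambda=k/s+\log s,\qquad M=\lfloor X^{1/(6000\Lambda)}\rfloor,\qquad d_i=\lfloor 2^{-i}k\rfloor,
\]
so that $d_{i+1}=\lfloor d_i/2\rfloor$. It suffices to show that $\mu(\bff;X)\ll 1/M$. Let $I$ be the least non-negative integer with $d_I<8k/s$. When $i<I$, we have $d_i\ge 8$ and $2^i\le s/8$. It follows that
\begin{equation}\label{6.2}
I\le s/8,\qquad I\le 2\log s,\qquad 2\le d_I<8k/s.
\end{equation}
Put $X_0=X$, and for $0\le i<I$ define
\[
t_i=\lceil 2^{-i/2}s/16\rceil,\qquad b_i=100+\lceil 6d_i/t_i\rceil,\qquad R_i=M^{b_i},
\]
\[
Z_i=\lfloor X_i/(2R_i)\rfloor,\qquad X_{i+1}=X_iR_i^{-5}.
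\]
Then $b_i\le 101+96\cdot 2^{-i/2}k/s\le 197\Lambda$. Since $\sum_{i\ge 0}2^{-i/2}<7/2$, we find from (\ref{6.2}) that
\[
\sum_{0\le i<I}b_i\le 202\log s+336k/s\le 336\Lambda .
\]
Consequently
\begin{equation}\label{6.3}
X_I\ge M^{4320\Lambda}\qquad\text{and}\qquad Z_i\ge X_i/(4R_i)\ge X_I\ge R_i^{20}\quad(0\le i<I).
\end{equation}
Also $Z_i\le X\le M^{12000\Lambda}$. Thus Lemmas \ref{lemma5.3} and \ref{lemma6.1} may be applied with the parameters bearing the suffix $i$.

Next we reduce each of the polynomials $f_a$ separately. A \emph{model for $f_a$ at level $i$} consists of a natural number $u\le X/X_i$ and a real polynomial $F$, of degree at most $d_i$ and with $F(0)=0$, such that
\begin{equation}\label{6.4}
\|f_a(ux)-F(x)\|\le i/M\qquad(x\in\dbZ,\ 0\le x\le X_i).
\end{equation}
At level $0$ we take $u=1$ and $F=f_a$. Suppose that we have a model at a level $i<I$, with $F(x)=\sum_j\alpha_jx^j$, and apply Lemma \ref{lemma5.3} to $F$. If alternative (i) holds, we say that $f_a$ \emph{halts at level $i$}, and we reduce it no further. Otherwise alternative (ii) supplies a natural number $v\le R_i^2$. For $0\le x\le X_{i+1}$ we then have $vx\le X_iR_i^{-3}$, and (\ref{6.3}) gives
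\[
\sum_{d_{i+1}<j\le d_i}\|\alpha_j(vx)^j\|\le\sum_{j\ge 1}(vx/Z_i)^j\le\sum_{j\ge 1}(4R_i^{-2})^j\le 1/M.
\]
So the integer $uv$ and the polynomial $\sum_{j\le d_{i+1}}\alpha_j(vx)^j$ form a model at level $i+1$. In this way, each $f_a$ either halts at a level below $I$ or acquires a model at level $I$.

When $I\ge 1$ we have $s\ge 8$, and then (\ref{6.2}) shows that
\[
\sum_{0\le i<I}(2t_i-1)\le\sum_{0\le i<I}(2^{-i/2}s/8+1)\le\tfrac{7}{16}s+\tfrac18s\le s-2.
\]
When $I=0$ the sum is empty, and is again at most $s-2$. Hence either there is a level $i<I$ at which at least $2t_i$ of the polynomials halt, or else at least two of them have models at level $I$.

In the first case, we form two disjoint groups of $t_i$ polynomials halting at level $i$, and denote their models by $(u_a,F_a)$. We apply Lemma \ref{lemma6.1} to each group, and then use (\ref{3.2}). This produces integers $x_a$, with $1\le x_a\le 2R_iZ_i\le X_i$, for which
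\[
\Bigl\|\sum_aF_a(x_a)\Bigr\|\le 4/M,
\]
the sum being over both groups. In the second case, we apply Theorem \ref{theorem1.1} to two models at level $I$, say $(u_1,F_1)$ and $(u_2,F_2)$. By (\ref{6.2}) and (\ref{6.3}), there are integers $x_1,x_2\in[0,X_I]$, not both zero, with
\[
\|F_1(x_1)+F_2(x_2)\|\ll X_I^{-1/(2d_I)}\le 1/M.
\]

In either case we give the selected variables in (\ref{1.1}) the values $u_ax_a$, which do not exceed $X$, and we set the remaining variables equal to zero. It follows from (\ref{6.4}) that $\mu(\bff;X)\ll 1/M$, and the proof of Theorem \ref{theorem1.2} is complete.

\section{Other consequences}
Lemma \ref{lemma3.1} also yields a version of (\ref{1.2}) in which $e(\theta)$ is replaced by any bounded function with mean zero and frequencies of size at most $M$. The price is a factor $M^{1/(k-1)+\eps}$, whereas treating the frequencies one at a time would cost $M^{1/2}$. To shift the variable by amounts as large as $X$, we use a device of Wooley (see \cite[\S2]{Woo2012b} and \cite[\S2]{Woo2022}).

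\begin{lemma}\label{lemma7.1}
Let $f$, $X$ and $\Theta$ be as in Theorem \ref{theorem1.3}, and let $\Psi$ be a trigonometric polynomial satisfying the conditions (\ref{2.2}). Then
\[
\sum_{1\le x\le X}\Psi(f(x))\ll X(MX)^\eps(M^k\Theta)^{1/(k(k-1))}.
\]
\end{lemma}

\begin{proof}
Denote the sum by $S$. Take $d=k-1$ and $Z=2X$, so that $w=k(k-1)$. For $1\le y\le X$, define $\bfbet(y)$ by $f(z-y)=\alpha z^k+\psi(z;\bfbet(y))$, and put
\[
K(\gamma)=\sum_{1\le x\le X}e(-\gamma x),\qquad
G_\gamma(\bfbet)=\sum_{1\le z\le Z}e(\gamma z)\Psi(\alpha z^k+\psi(z;\bfbet)).
\]
Then $G_\gamma$ has the shape (\ref{2.1}), and for each $y$ orthogonality gives
\[
S=\int_0^1G_\gamma(\bfbet(y))e(-\gamma y)K(\gamma)\d\gamma .
\]
We have $\|K\|_1\ll\log(2X)$. On applying H\"older's inequality and averaging over $y$, we therefore deduce from Lemma \ref{lemma3.1} that
\[
|S|^w\ll X^{\eps-1}\sup_\gamma\sum_{1\le y\le X}|G_\gamma(\bfbet(y))|^w\ll\kappa M^kX^{w-1}(MX)^\eps ,
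\]
where $\kappa$ is the largest number of values of $y$ for which $\bfbet(y)$ lies in a single cell.

Since $\beta_{k-1}(y)+k\alpha y$ is independent of $y$, the quantity $\kappa$ is at most the number of integers $h$ with $|h|\le kX$ and $\|\alpha h\|\le X^{1-k}$. By (\ref{1.3}), any $q$ consecutive integers include $O(1+qX^{1-k})$ solutions of the last inequality. Thus
\[
\kappa\ll(1+X/q)(1+qX^{1-k})\ll X\Theta ,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.3}]
Write $\Xi=\delta^{-k}\Theta$. The integral in the theorem is at most $4\delta X$, so we may suppose that $\Xi\le 1$. Let $g(\theta)$ be the sign of $\rho(\theta)-2\delta X$, and put
\[
\Phi(\xi)=\frac{1}{2\delta}\int_{\xi-\delta}^{\xi+\delta}g(\theta)\d\theta .
\]
Then
\begin{equation}\label{7.1}
\int_0^1|\rho(\theta)-2\delta X|\d\theta
=2\delta\sum_{1\le x\le X}\Bigl(\Phi(f(x))-\int_0^1\Phi(\xi)\d\xi\Bigr).
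\end{equation}
The function $\Phi$ is bounded by $1$ and has Lipschitz constant at most $1/\delta$. Convolution with a Jackson kernel therefore gives a trigonometric polynomial $\Phi_M$ of degree at most $M$, bounded by $1$ and with the same mean as $\Phi$, such that $\Phi-\Phi_M\ll(\delta M)^{-1}$.

We take $M=\lceil\delta^{-1}\Xi^{-1/k^2}\rceil$. Since $X^{-1}\le\Theta\le\Xi\le 1$, we have $M\ll X$ and $M^k\Theta\ll\Xi^{1-1/k}$. Now apply Lemma \ref{lemma7.1} to $\frac12(\Phi_M-\int\Phi)$. The sum on the right hand side of (\ref{7.1}) is then seen to be
\[
\ll X(\delta M)^{-1}+X^{1+\eps}(M^k\Theta)^{1/(k(k-1))}\ll X^{1+\eps}\Xi^{1/k^2},
\]
which proves the theorem.
\end{proof}

Theorem \ref{theorem1.3} gives an inhomogeneous counterpart of Theorem \ref{theorem1.1}. Suppose that $f_1$ and $f_2$ have degree $k$, and that each leading coefficient has an approximation (\ref{1.3}) with $X\le q\le X^{k-1}$. Take $\delta=X^{-1/k+\eta}$, with $0<\eta<1/k$ fixed. Then for large $X$ the values of each polynomial come within $\delta$ of more than half of the circle. Hence, for \emph{every} real number $\theta$, the inequality
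\[
\|f_1(x_1)+f_2(x_2)-\theta\|\le 2X^{-1/k+\eta}
\]
has a solution with $1\le x_1,x_2\le X$.

We close with two comments on the limits of the method. The factor $M^{d+1}$ in Lemma \ref{lemma3.2} cannot be reduced, as one sees by taking $\calV$ to be the subgroup of $\dbT$ of order $\lfloor M/8\rfloor$, and $\calU=\calV^{d+1}$. On the other hand, the term $\log s$ in Theorem \ref{theorem1.2} arises only because each level of the descent in \S6 costs a fixed power of $M$. We expect that it can be removed, but we have not been able to do so.

\begin{thebibliography}{99}

\bibitem{Bak1986}
R. C. Baker, \emph{Diophantine inequalities}, London Math. Soc. Monogr. (N.S.), vol. 1, Oxford University Press, Oxford, 1986.

\bibitem{Bak2016}
R. C. Baker, \emph{Small fractional parts of polynomials}, Funct. Approx. Comment. Math. \textbf{55} (2016), no. 1, 131--137.

\bibitem{BGHS2021}
D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sobolev improving for averages over curves in $\dbR^4$}, Adv. Math. \textbf{393} (2021), article 108089.

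\bibitem{BD2015}
J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), no. 1, 351--389.

\bibitem{BDG2016}
J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), no. 2, 633--682.

\bibitem{Coo1972}
R. J. Cook, \emph{The fractional parts of an additive form}, Proc. Cambridge Philos. Soc. \textbf{72} (1972), 209--212.

\bibitem{GGW2022}
S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\dbR^n$}, arXiv:2211.09508.

\bibitem{GLYZ2021}
S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), no. 6, 1983--1998.

\bibitem{Hei1948}
H. Heilbronn, \emph{On the distribution of the sequence $n^2\theta$ (mod $1$)}, Quart. J. Math. Oxford Ser. \textbf{19} (1948), 249--256.

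\bibitem{Hu2026}
X. Hu, \emph{Improved Weyl bounds on short intervals}, arXiv:2609.02478.

\bibitem{JO2026}
S. Jeon and C. Oh, \emph{Positive measure for restricted projections along smooth non-degenerate curves}, arXiv:2608.21822.

\bibitem{Mon1994}
H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conf. Ser. in Math., vol. 84, Amer. Math. Soc., Providence, RI, 1994.

\bibitem{Pet2012}
G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), no. 6, 721--733.

\bibitem{PS2007}
M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), no. 1, 61--103.

\bibitem{Vau1997}
R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, Cambridge, 1997.

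\bibitem{Woo1995}
T. D. Wooley, \emph{New estimates for smooth Weyl sums}, J. London Math. Soc. (2) \textbf{51} (1995), no. 1, 1--13.

\bibitem{Woo2012a}
T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. (2) \textbf{175} (2012), no. 3, 1575--1627.

\bibitem{Woo2012b}
T. D. Wooley, \emph{The asymptotic formula in Waring's problem}, Internat. Math. Res. Notices (2012), no. 7, 1485--1504.

\bibitem{Woo2019}
T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), no. 4, 942--1016.

\bibitem{Woo2022}
T. D. Wooley, \emph{Subconvexity and the Hilbert--Kamke problem}, arXiv preprint, 2022.

\bibitem{Yeo2022}
K. Yeon, \emph{Small fractional parts of polynomials and mean values of exponential sums}, arXiv:2210.03085.

\end{thebibliography}
\end{document}
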